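\documentclass[10pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,cite,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\rn{\mathbb{R}^N}
\def\DD{\mathbb{D}}
\def\eps{\varepsilon}
\def\vr{\varrho}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cX{\mathcal{X}}
\def\fg{\mathfrak{g}}
\def\fk{\mathfrak{k}}
\def\nn{\mathbf{n}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{Solvability of the pure critical exponent problem in bounded domains}
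\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, in every dimension $N\geq3$, the smooth bounded domains in which the Dirichlet problem for $-\Delta u=|u|^{2^*-2}u$ has a nontrivial solution. Either the Poho\v{z}aev identity of some conformal vector field excludes all nontrivial solutions, or there are infinitely many sign-changing ones. No symmetry, topology, smallness or genericity is assumed. The solutions are assembled from rings of bubbles, which we arrange into clusters with prescribed multipole moments.
\smallskip

\emph{Key words and phrases:} Critical exponent, Poho\v{z}aev identity, sign-changing solutions.
\smallskip

\emph{2020 Mathematics Subject Classification:} 35J61, 35B33, 35J25, 35B44.
\end{abstract}

\section{Introduction}

Let $\Omega$ be a smooth bounded domain in $\rn$, $N\geq3$, with outer unit normal $\nu$, and let $2^*:=\frac{2N}{N-2}$. We ask when the problem
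\begin{equation}\label{eq:problem}
-\Delta u=|u|^{2^*-2}u,\qquad u\in D^{1,2}_0(\Omega),
\end{equation}
has a nontrivial solution.

Poho\v{z}aev's identity \cite{po} shows that there is none if $\Omega$ is starshaped. Coron \cite{c} found a positive solution when $\Omega$ has a small hole, and Bahri and Coron \cite{bc} found one whenever $\Omega$ has nontrivial reduced homology with $\mathbb Z_2$-coefficients. Brezis \cite{b} asked whether noncontractibility is enough. Topology cannot give the whole answer, since there are solutions in some contractible domains that are close to noncontractible ones \cite{d1,di,pa}. Sign-changing solutions are known in domains with symmetries or small holes; see, for instance, \cite{cw,cf,dm}. Recently, Clapp, Faya and Salda\~na \cite{cfs} found the same contrast between starshaped sets and sets with thin holes for an equation in $\rn$ whose nonlinearity changes sign across $\partial\Omega$. Their work was our starting point. Here we return to the model problem \eqref{eq:problem} and close the gap between existence and nonexistence.

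Let $\fg$ be the space of conformal vector fields
$$X(x)=a+\lambda x+Mx+2(b\cdot x)x-|x|^2b,\qquad a,b\in\rn,\quad\lambda\in\R,\quad M^T=-M.$$
We call $\Omega$ \emph{conformally starshaped} if there is $X\in\fg$ such that $X\cdot\nu\geq0$ and $X\cdot\nu\not\equiv0$ on $\partial\Omega$.

\begin{theorem}\label{thm:main}
Let $N\geq3$.
\begin{itemize}
\item[$(i)$] If $\Omega$ is conformally starshaped, then $u=0$ is the only solution of \eqref{eq:problem}.
\item[$(ii)$] Otherwise, \eqref{eq:problem} has a sequence of sign-changing solutions $(u_n)$ with $\int_\Omega|\nabla u_n|^2\to\infty$.
\end{itemize}
\end{theorem}

Statement $(i)$ is the classical argument; see \cite{r} for the use of conformal fields. Our contribution is its converse $(ii)$. Thus, solvability is decided by a family of linear inequalities in the $\frac12(N+1)(N+2)$ coefficients of $X$. In particular, Brezis' question has an affirmative answer if solutions may change sign.

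\begin{corollary}\label{cor:top}
If $\Omega$ is not contractible, then \eqref{eq:problem} has infinitely many sign-changing solutions.
\end{corollary}

The theorem also applies to domains with no topology at all.

\begin{example}
Two balls with disjoint closures, joined by a sufficiently thin tube of revolution around the line of their centers, form a domain that is not conformally starshaped. Otherwise, averaging over $O(N-1)$, normalizing and letting the tube shrink, we would get an axially symmetric $X\neq0$ with $X\cdot\nu\geq0$ on both spheres. On the axis, $X$ would be a nonzero polynomial of degree at most two with weakly alternating signs at four points, which is impossible.
\end{example}

Positive solutions behave differently. Dancer \cite{d2} showed that there are none in nearly starshaped domains; see also \cite{ccl}. Our method says nothing about the following case of Brezis' question.

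\begin{question}
Does \eqref{eq:problem} have a positive solution if $\Omega$ has the homology of a point but is not simply connected?
\end{question}

Our construction starts from the crown configuration of del Pino, Musso, Pacard and Pistoia \cite{dmpp}, in which one bubble is surrounded by a ring of $k$ bubbles of the opposite sign. Crowns were used as blow-up profiles by Musso and Wei \cite{mw2}, Deng and Musso \cite{dm}, and Sun, Wei and Yang \cite{swy}. In those reductions, a perturbation of the equation or a small hole fixes the scale. We have no such perturbation. Instead, we remove one bubble from the ring and let the rest of $\Omega$ take its place. The integer $k$ then fixes the scale. If several crowns are used, the ratios of their sizes become continuous parameters in the limit $k\to\infty$. We call the limit objects \emph{particles}.

From far away, a particle looks like a quadrupole. We show that particles can be bound into rigid clusters whose multipole moments can be prescribed up to any order. A fine lattice of these clusters can imitate any positive source in $\Omega$ that satisfies the Poho\v{z}aev identities. This step is in the spirit of the constructions of Nash \cite{n} and of Cioranescu and Murat \cite{cm}. One more cluster makes the resulting equilibrium nondegenerate, and degree theory turns it into solutions of \eqref{eq:problem}. The interaction energy that we use goes back to Bahri, Li and Rey \cite{blr}. The Fourier analysis of the ring follows Musso and Wei \cite{mw1}; see also \cite{ls}. We prove the uniform estimates that we need.

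The rest of the paper has five sections. Section \ref{sec:poh} draws the consequences of the Poho\v{z}aev identity. Section \ref{sec:limit} introduces the limit problem and reduces Theorem \ref{thm:main}$(ii)$ to two statements about it. The clusters are built in Section \ref{sec:bodies}, and the two statements are proved in Sections \ref{sec:eq} and \ref{sec:pde}.

\section{The Poho\v{z}aev obstruction}\label{sec:poh}

Set $s:=\frac{N-2}{2}$ and $\Gamma(x):=|x|^{2-N}$, so that $-\Delta\Gamma=c_N\delta_0$. After multiplying $u$ by a constant, we write the equation as
$$-\Delta u=\gamma(u):=N(N-2)|u|^{2^*-2}u.$$
A M\"obius map $g$ and a field $X\in\fg$ act on functions by
$$gu:=|\det Dg^{-1}|^{s/N}u\circ g^{-1},\qquad Xu:=X\cdot\nabla u+\tfrac sN(\dv X)u.$$
Both actions preserve harmonicity. The Poho\v{z}aev identity consists of the formulas
\begin{equation}\label{eq:poh}
\gamma(u)Xu=\tfrac{N(N-2)}{2^*}\dv(|u|^{2^*}X),\qquad \int_\Omega(-\Delta u)Xu=-\frac12\int_{\partial\Omega}|\partial_\nu u|^2X\cdot\nu\quad\text{if }u|_{\partial\Omega}=0.
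\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}$(i)$]
Solutions belong to $C^2(\overline\Omega)$. By \eqref{eq:poh}, $\partial_\nu u=0$ on the nonempty open part of $\partial\Omega$ where $X\cdot\nu>0$. Unique continuation gives $u=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}, assuming Theorem \ref{thm:main}]
Let $\Omega$ be conformally starshaped. The flow of $-X$ maps $\Omega$ into itself and strictly decreases its volume. Hence this flow is not relatively compact in the M\"obius group, so it is loxodromic or parabolic. Its backward limit point is not in $\Omega$, because the complement of $\Omega$ is backward invariant. Therefore, the flow moves every compact subset of $\Omega$, within $\Omega$, into an arbitrarily small ball $B$ centered at a point of $\overline\Omega$. As $B\cap\Omega$ is contractible, all homotopy groups of $\Omega$ vanish. So $\Omega$ is contractible.
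\end{proof}

By a \emph{field} we mean from now on a function $\Phi$ that is harmonic outside a compact set and vanishes at infinity. If $f$ is harmonic near this set, we put
$$\la\Phi,f\ra:=c_N^{-1}\int(-\Delta\tilde\Phi)f,$$
where $\tilde\Phi$ is any smoothing of $\Phi$ near that set. Thus, $\la\Gamma(\cdot-x),f\ra=f(x)$. This pairing is M\"obius invariant, and it is symmetric for fields with disjoint singular sets. We call the element $X\mapsto\la\Phi,Xf\ra$ of $\fg^*$ the \emph{force} of $f$ on $\Phi$. Two fields exert opposite forces on each other.

Let $H\Phi$ be the harmonic function in $\Omega$ that equals $\Phi$ on $\partial\Omega$. Given fields $\Phi_a$ with disjoint singular sets in $\Omega$, we write
\begin{equation}\label{eq:fa}
\Phi:=\sum_a\Phi_a,\qquad h:=\Phi-H\Phi,\qquad f_a:=h-\Phi_a.
\end{equation}
Let $\fk:=\{X\in\fg:X\cdot\nu\equiv0\}$, and let $\fk^\perp\subset\fg^*$ be its annihilator. Applying \eqref{eq:poh} to a smoothing of $h$, we get
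\begin{equation}\label{eq:total}
\sum_a\la\Phi_a,Xf_a\ra=0\qquad\text{for every }X\in\fk.
\end{equation}
The hypothesis of Theorem \ref{thm:main}$(ii)$ enters only through the next lemma.

\begin{lemma}\label{lem:source}
If $\Omega$ is not conformally starshaped, there is an affine family $\vr_\mu\in C_c^\infty(\Omega)$, $\mu\in\fk^\perp$, such that the solutions of $-\Delta h_\mu=c_N\vr_\mu$, $h_\mu|_{\partial\Omega}=0$, satisfy $h_0>0$ in $\Omega$ and
$$\int_\Omega\vr_\mu\,Xh_\mu=\mu(X)+O(|\mu|^2|X|).$$
\end{lemma}

\begin{proof}
For smooth $\sigma>0$ on $\partial\Omega$ let $T(\sigma)\in\fk^\perp$ be the functional $X\mapsto\int_{\partial\Omega}\sigma^2X\cdot\nu$. The image of $T$ is a convex cone. The variations $\sigma\,Y\cdot\nu$, $Y\in\fg$, show that $T$ is a submersion, so this cone is open in $\fk^\perp$. If it missed $0$, separation would give $X\notin\fk$ with $X\cdot\nu\geq0$. Hence $T(\sigma_0)=0$ for some $\sigma_0$.

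Move the measure $\sigma\,dS$ to the inner parallel surface at distance $\eps$ and mollify it. As $\eps\to0$, the normal derivative of its Green potential tends to $-c_N\sigma$ in $L^2(\partial\Omega)$. Now apply the inverse function theorem on a finite dimensional affine space through $\sigma_0$ on which $T$ is a local diffeomorphism.
\end{proof}

\section{The limit problem}\label{sec:limit}

We begin with the energy of a ring of bubbles. Let $S_k\subset\R^{N+1}$ be the sphere of radius $\rho_k:=k/2\pi$, and let $z_j^0$, $j\in\mathbb Z/k$, be equally spaced points on a great circle. For $v=(\alpha_j,\xi_j)_j$, with $\alpha_j\in\R$ and $\xi_j$ tangent to $S_k$ at $z^0_j$, put $z_j:=(1-|\xi_j|^2/\rho_k^2)^{1/2}z_j^0+\xi_j$ and
$$E_k(v):=\sum_{i<j}\frac{(1+\alpha_i)(1+\alpha_j)}{|z_i-z_j|^{N-2}}-\Lambda_k\sum_j(1+\alpha_j),\qquad\Lambda_k:=\sum_{j\neq0}|z_j^0-z_0^0|^{2-N}.$$
Note that $\Lambda_k\asymp1$ if $N\geq4$ and $\Lambda_k\asymp\log k$ if $N=3$. Let $j_k:=\lfloor k/4\rfloor$. To remove rotations, we work in the space $\cX_k$ of those $v$ such that $\xi_0=0$ and $\xi_{j_k}$ is tangent to the circle, with the norm
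$$\|v\|^2:=\sum_j\big(\alpha_j^2+|\xi_{j+1}-\xi_j|^2\big).$$

\begin{lemma}\label{lem:ring}
We have $E_k'(0)=0$. There is $C$, independent of the large integer $k$, such that $A_k:=E_k''(0):\cX_k\to\cX_k^*$ satisfies $\|A_k^{-1}\|\leq C$, and $\|E_k'''(v)\|\leq C$ if $\|v\|\leq1/C$.
\end{lemma}

\begin{proof}
The first statement follows from symmetry and the choice of $\Lambda_k$. For fixed $n\leq k/2$, the relative changes of the chords $z_{j+n}-z_j$ have $\ell^2$-norm at most $C\|v\|$ and $\ell^\infty$-norm at most $Cn^{-1/2}\|v\|$. Every third derivative with respect to $(\alpha,z)$ involves at least one of them, so it is bounded by $C\sum n^{2-N-1/2}$. The second and third derivatives of $\xi\mapsto z$ are $O(k^{-1/2})$ and $O(k^{-3/2})$. They multiply the second and first derivatives of the sum, which are $O(\log k)$ and $O(k^{1/2}\log k)$. This bounds $E_k'''$.

On the space of all $v$, the Hessian is diagonalized by the Fourier modes $e^{imt_j}$, $t_j:=2\pi j/k$. It suffices to take $0\leq m\leq k/2$. With $d_j:=2\sin(t_j/2)$, put
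$$g_m:=\sum_{j=1}^{k-1}\frac{1-\cos mt_j}{d_j^N},\qquad a_m:=g_{m+1}-2g_m+g_{m-1}=\sum_{j=1}^{k-1}\frac{\cos mt_j}{d_j^{N-2}}.$$
We measure displacements in angles and omit the factor $\rho_k^{2-N}$. Then each direction normal to the circle has the symbol $-2s(g_m-g_1)$. The charge and the tangential displacement have the symbol
$$\begin{pmatrix}a_m&-ib_m\\ ib_m&c_m\end{pmatrix},\qquad b_m=s(g_{m+1}-g_{m-1}),\quad c_m=2s(N-1)g_m-s^2(a_0-a_m).$$
The norm gives weight $1$ to charges and weight comparable to $1+m$ to angles. The tangential mode $m=0$ and the normal modes $m=\pm1$ are the rotations. The projection onto $\cX_k$ along them is uniformly bounded, because $|\xi_i-\xi_j|\leq k^{1/2}\|v\|$. So it suffices to bound the inverses of the remaining normalized symbols along sequences with $2\pi m/k\to\theta$.

If $\theta>0$, then $\rho_k^{-N}g_m\to g(\theta):=2\sum_{j\geq1}(1-\cos j\theta)j^{-N}>0$, and the normalized determinant tends to a nonzero multiple of $(N-2)g'^2-(N-1)gg''$. The function $g''$ is strictly decreasing on $(0,\pi]$, as one sees by writing $j^{2-N}$ as a Laplace transform and summing the Poisson kernel. Since $(g'^2-2gg'')'=-2gg'''$, we get $g'^2>2gg''$. As $N-1\leq2(N-2)$, it follows that $(N-2)g'^2>(N-1)gg''$.

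If $\theta=0$, then $g_m\sim m^2a_m/2$, which settles the normal directions and the mode $m=0$. For $N\geq4$ we have $a_m\sim a_0$ and $b_m^2-a_mc_m\sim s(N-3)m^2a_0^2$. For $N=3$, the formulas above give, by telescoping,
$$b_m^2-a_mc_m=\sum_{l=0}^{m-1}(a_l-a_{l+1})\big(g_l+g_{l+1}-\tfrac12g_1\big),\qquad a_l-a_{l+1}=\cot\frac{(2l+1)\pi}{2k}.$$
Since $g_l\asymp l^2k\log(k/l)$, the normalized determinant has modulus at least $c\log(k/m)$. The normalized entries are $O(\log(k/m))$, so the inverse is bounded.
\end{proof}

For $k=\infty$ we take $z_j=je_1+\xi_j\in\rn$, $j\in\mathbb Z$, with $\xi_0=0$ and the same norm. We define $E_\infty$ by the Taylor expansion of the formal sum without its constant term. Its quadratic part $A_\infty$ is given by the limit symbols, so it has a bounded inverse. The remainder is analytic near $0$, by the first part of the proof. If $N=3$ the symbols have a logarithmic singularity, and we regard $E_\infty$ as a function on the form domain of $|A_\infty|$. In all cases, $E_\infty''(v)$ is an isomorphism for small $v$. With
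$$F_v(z):=\sum_{j\neq0}\big[(1+\alpha_j)\Gamma(z-z_j)-|j|^{2-N}\big],$$
the derivatives of $E_\infty$ with respect to $\alpha_0$ and $z_0$ are $F_v(0)$ and $(1+\alpha_0)\nabla F_v(0)$. So $E_\infty(v)-(1+\alpha_0)F_v(0)$ does not depend on $\alpha_0$, and it is unchanged by a common translation of the points $z_j$, $j\neq0$. It is the energy of the chain with one point removed.

\begin{definition}
A state of a \emph{particle} of amplitude $\omega>0$ is a pair $(g,(\alpha_j,\xi_j)_{j\neq0})$, where $v$ is small and $g$ is a M\"obius map sending a point near $0$ to $\infty$. Pairs are identified if they differ by a small translation of the chain or by an orthogonal map preserving its axis. The field and the energy of the state are
$$\Phi:=\omega\,gF_v,\qquad E:=\omega^2\big(E_\infty(v)-(1+\alpha_0)F_v(0)\big).$$
\end{definition}

The states form a Hilbert manifold. The M\"obius group acts on it locally, $E$ is invariant and $\Phi$ is equivariant. A nonzero variation of the state changes a pole or a charge of $\Phi$.

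Let $\Phi_v$ be the field with $\omega=1$ and $g(z)=(1+\alpha_0)^{1/s}z/|z|^2$. The vector $v$, together with the $N$ translations and the $N-1$ rotations that tilt the axis, gives local coordinates for the states. In these coordinates
\begin{equation}\label{eq:chart}
E+\la\Phi_v,f\ra=E_\infty(v)+\la\Phi_v,f-1\ra.
\end{equation}
For $v=0$ and $|x|>1$, with $\zeta$ the Riemann zeta function,
\begin{equation}\label{eq:quad}
\Phi_0(x)=\sum_{j\neq0}|j|^{2-N}\big(\Gamma(x-e_1/j)-\Gamma(x)\big)=\zeta(N)\,\partial_1^2\Gamma+\frac{\zeta(N+2)}{12}\,\partial_1^4\Gamma+\cdots.
\end{equation}

Fix a small $\eps_0>0$, depending only on $N$, and use the notation \eqref{eq:fa}. A finite set of particles in $\Omega$ is \emph{admissible} if they lie in disjoint closed balls $B_a\subset\Omega$ with the following property. After a similarity taking $B_a$ to $\overline{B_4(0)}$ and division by a positive constant, $\Phi_a=\Phi_v$ with $\|v\|<\eps_0$, and $\|f_a-1\|_{C^1}<\eps_0^2$. An \emph{equilibrium in $\Omega$} is a nonempty admissible critical point, for fixed amplitudes, of
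$$\cE_\Omega:=\sum_aE_a+\sum_{a<b}\la\Phi_a,\Phi_b\ra-\tfrac12\la\Phi,H\Phi\ra.$$
This function is invariant under the flows of $\fk$, by \eqref{eq:total}, and its Hessian is Fredholm. We call an equilibrium \emph{nondegenerate} if no nonzero element of $\fg$ fixes it and the kernel of the Hessian consists of the motions generated by $\fk$.

Theorem \ref{thm:main}$(ii)$ follows at once from the next two results.

\begin{theorem}\label{thm:eq}
If $\Omega$ is not conformally starshaped, there is a nondegenerate equilibrium in $\Omega$.
\end{theorem}

\begin{theorem}\label{thm:pde}
If there is a nondegenerate equilibrium in $\Omega$, then \eqref{eq:problem} has sign-changing solutions of arbitrarily large energy.
\end{theorem}

\section{Clusters with prescribed moments}\label{sec:bodies}

This section takes place in $\rn$. The \emph{moments of order $j$} of a field are its pairings with the homogeneous harmonic polynomials of degree $j$. A \emph{multipole} is a finite linear combination of derivatives of $\Gamma$ with a common pole. A \emph{block} is a multipole without terms of order $0$ or $1$ that is free to move by rigid motions. It has energy $E=0$.

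Consider a finite system of particles, or of blocks, with total field $\Phi$. Its energy in an external harmonic function $f$ is
$$\sum_aE_a+\sum_{a<b}\la\Phi_a,\Phi_b\ra+\la\Phi,f\ra.$$
A \emph{body} is a critical point for $f=1$ that is nondegenerate modulo rigid motions (and admissible, in the case of particles). A single particle with $v=0$ is a body, by \eqref{eq:chart}. Bodies can be dilated, and they persist under small changes of their parameters, which are the amplitudes of the particles or the coefficients of the blocks.

Fix a slice transversal to the rigid motions of a body. For $f$ near $1$ the energy has a unique nearby critical point on the slice. We denote its value by $\cE(f)$. Then $\cE'(f)$ is its field $\Phi(f)$, and we call $\Pi:=\cE''(f)$ the \emph{polarizability}. For a body of particles, the motion generated by $X\in\fg$ is the sum of a rigid motion and a vector tangent to the slice. So there is $\tilde X\in\fg$, depending smoothly on $f$ and differing from $X$ by a Killing field, such that
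\begin{equation}\label{eq:ward}
\la\Phi(f),\tilde Xf\ra=0.
\end{equation}
The functions $X1$ are exactly the affine functions. Hence, if $f$ is constant, the moments of orders $0$ and $1$ vanish. Our aim is the following result.

\begin{theorem}\label{thm:body}
For every $L\geq2$ there is a body of particles such that
\begin{itemize}
\item[$(a)$] its moments of order at most $L$ vanish,
\item[$(b)$] its moments of orders $2,\ldots,L$ are a submersive function of the parameters,
\item[$(c)$] $\Pi$ is positive definite on the harmonic polynomials with terms of degrees $2,\ldots,L$.
\end{itemize}
\end{theorem}

We first show that distant bodies behave like blocks.

\begin{lemma}\label{lem:far}
Let $\ell\geq2$. Take finitely many bodies, converging as $R\to\infty$, whose fields $\Phi_a$ have moments of order $j<\ell$ of size $O(R^{j-\ell})$. Set $P_a:=R^{N-2+\ell}\Phi_a(R\,\cdot)$. Let $g_a$ be rigid motions with distinct centers $x_a$. Place the bodies at $Rx_a$, with the same orientations, in the field $1+R^{2-N-\ell}\chi(\cdot/R)$. After eliminating the slice variables, the energy is a constant plus
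$$R^{2-N-2\ell}\Big(\sum_{a<b}\la g_aP_a,g_bP_b\ra+\sum_a\la g_aP_a,\chi\ra+O(R^{-N})\Big).$$
The estimate holds with derivatives in $g_a$, in the harmonic polynomial $\chi$, and in the rescaled moments.
\end{lemma}

\begin{proof}
Each body lies in a field $1+\phi_a$ with $D^j\phi_a=O(\eta R^{-j})$, where $\eta:=R^{2-N-\ell}$. The implicit function theorem eliminates the slice variables, and the displayed sums are the terms of first order. The next ones are $\frac12\Pi_a(\phi_a,\phi_a)$. Since no moments of order $0$ or $1$ appear in a constant field, $\Pi_a(1,p)=0$ for affine $p$. So these terms are $O(\eta^2R^{-2})$. For the same reason, the induced fields interact with energy $O(\eta^2R^{-N-2})$. The rest is $O(\eta^3)$.
\end{proof}

Homogeneous blocks cannot fix their own scale, so we need one more observation.

\begin{lemma}\label{lem:scale}
Let $e_\eta(y,t)=e_0+\eta e_1+o(\eta)$, with derivatives, be invariant under rigid motions of the configuration $y$. Assume that $e_0$ and $e_1$ are homogeneous under dilations, of distinct nonzero degrees $p$ and $q$. Let $y_0$ be a critical point of $e_0(\cdot,t_0)$ that is nondegenerate modulo similarities, with $\partial_te_0\neq0$ and $e_1\neq0$ at $(y_0,t_0)$. Then, near this point, the set $\{\partial_ye_\eta=0\}$ is a manifold that converges in $C^1$ as $\eta\to0$. For small $\eta\neq0$, its points are nondegenerate modulo rigid motions.
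\end{lemma}

\begin{proof}
Eliminating everything but the scale $r$ leaves $c(t)r^p+\eta(c_1(t)r^q+o(1))$, with $c(t_0)=0$, $c'(t_0)\neq0$ and $c_1(t_0)\neq0$. At a critical point the second derivative is $\eta(q(q-p)c_1r^{q-2}+o(1))$.
\end{proof}

Let $\DD$ be the space of traceless diagonal matrices $A=\mathrm{diag}(A_1,\ldots,A_N)$. We identify $A$ with the quadrupole $\partial_A\Gamma$, where $\partial_A:=\sum A_j\partial_j^2$. The \emph{axial multipoles} of order at most $m+2$ form the space
$$\cA_m:=\Big\{\sum_{j=0}^m\partial_1^j\partial_{P_j}\Gamma:P_j\in\DD\Big\}.$$
We say that $P\in\cA_m$ is \emph{realized} if there is a smooth family of bodies, indexed by a neighborhood of $P$ in $\cA_m$, each having the same moments as its index up to order $m+2$. For $P$ of pure order $m+2$, this condition defines an open cone.

Lemma \ref{lem:far} yields a \emph{substitution principle}. Suppose that a body consists of blocks in $\cA_m$ whose top order parts are realized. Then the blocks can be replaced by the realizing bodies. After rescaling, the moments of the new body up to any fixed order, their derivatives in the parameters, and the polarizability are as close as we wish to the old ones. Indeed, moments and polarizability are derivatives with respect to $\chi$.

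Up to a positive constant, two quadrupoles $A,B$ separated by $re$, $|e|=1$, have energy
$$r^{-N-2}\big[2\tr AB-4(N+2)\,e\cdot ABe+(N+2)(N+4)(e\cdot Ae)(e\cdot Be)\big].$$
Let $\kappa:=N(N+2)$. For $A,B\in\DD$ and $e=e_1$, the bracket is the scalar product
$$(A,B):=2\tr AB+\kappa A_1B_1.$$
If $A$ and $B$ are rotated by angles $\alpha$ and $\beta$ in the plane $(1,i)$, its second order term is
\begin{equation}\label{eq:bend}
-A'(2B'+\kappa B_1)\alpha^2-4(N+1)A'B'\alpha\beta-B'(2A'+\kappa A_1)\beta^2,
\end{equation}
where $A':=A_1-A_i$ and $B':=B_1-B_i$. For rotations in a plane $(j,l)$ with $j,l\geq2$, it is
\begin{equation}\label{eq:twist}
-2(A_j-A_l)(B_j-B_l)(\alpha-\beta)^2.
\end{equation}
A system of axial multipoles on the $x_1$-axis is invariant under the reflections $x_j\mapsto-x_j$, $j\geq2$. So it is critical as soon as the axial forces vanish. Its Hessian splits into an \emph{axial} part, a \emph{bending} part for each plane $(1,i)$, and a \emph{twisting} part for each plane $(j,l)$. The bodies of particles in the next two propositions inherit these symmetries. Therefore, their moments up to order $3$ are those of an element of $\cA_1$.

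\begin{proposition}\label{prop:Q}
For every $A$ in an open dense cone of $\DD$, some element of $\cA_1$ with quadrupole part $A$ is realized by bodies of particles.
\end{proposition}

\begin{proof}
By \eqref{eq:quad}, a particle with axis $e_j$ has quadrupole $tQ_j$, where $Q_j:=e_j\otimes e_j-I/N$ and the weight $t>0$ is arbitrary. For distinct $j,l\geq2$,
$$(Q_1,Q_1)=N^2-1,\qquad(Q_1,Q_j)=-(N+1),\qquad(Q_j,Q_j)=3,\qquad(Q_j,Q_l)=1.$$
We place quadrupoles $t_aQ_{j_a}$ at points $x_1<\cdots<x_M$ of the axis. We use words $(j_a)$ that begin with $1,2,1,3,1,\ldots,N,1$ and continue with pairs of distinct letters, so $M$ is odd. The equilibrium condition is $K(x)t=0$, where $K$ is the skew-symmetric matrix
$$K_{ab}=(Q_{j_a},Q_{j_b})\sgn(x_a-x_b)|x_a-x_b|^{-N-3}.$$

\textbf{Step 1:} For generic $x$, the kernel of $K(x)$ is a line, the equilibrium is nondegenerate modulo similarities, and the map $(x,t)\mapsto(\sum t_aQ_{j_a},\sum x_at_aQ_{j_a})$ is a submersion on the set of equilibria.

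These are rational conditions on $x$. So one example suffices, and its weights may have any signs. Start from $Q_1$ and append the pairs successively, each with much smaller weights than the previous ones. Then the total quadrupole $A$ stays near $Q_1$, and $A_j\neq A_l$ unless neither letter has occurred.

Put the next pair $(j,l)$ at $y$ and $y+d$, with $y$ large and then $d$ small. Let $\mu_j(y)$ be the energy of $Q_j$ in the field of the old quadrupoles. The rank of $K$ grows by two. The new weights $t,t'$ are of order $w:=d^{N+3}$, and $t\mu_j'+t'\mu_l'=o(w)$. The new variables are the relative position of the pair, the two orientations, and the common position. The Hessian in the first is of order $w/d$, and all other new entries are $O(w)$. So it suffices to check the following leading terms.
\begin{itemize}
\item \emph{Relative position.} The axial coefficient is a nonzero multiple of $(Q_j,Q_l)$. By \eqref{eq:bend} with $\alpha=\beta$, the transversal ones are nonzero multiples of $\frac12(Q_j,Q_l)+4Q_j'Q_l'+N\big(Q_j'(Q_l)_1+Q_l'(Q_j)_1\big)$. This number is $-\frac{N+3}2$, $-\frac{3N+9}{2}$, $\frac12$ or $\frac32$.
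\item \emph{Orientations.} For large $y$ we may replace the old field by that of $A$. Since $2A'+\kappa A_1$ is near $N(N+1)$, formulas \eqref{eq:bend} and \eqref{eq:twist} give nonzero coefficients. The only exceptions are rotations that fix all the old quadrupoles, and these are rigid motions of the whole system.
\item \emph{Common transversal position.} Let $B:=tQ_j+t'Q_l$, so that $(A,B)=0$ to leading order. Eliminate $\beta$ in \eqref{eq:bend}. The result is linear in $B$, and for $A=Q_1$ it is $-\frac{2(N+2)}{N}B_i\alpha^2$. It is nonzero if the pair contains $1$ or $i$. Otherwise $B'=0$ and the result is $-\kappa A'B_1\alpha^2$, where $B_1\neq0$ because $A_j\neq A_l$.
\item \emph{Common axial position.} For the first pair this is the dilation. For later pairs, the rational function $\mu_j'/\mu_l'$ takes different values at two of the old points. So its derivative is nonzero for generic $y$.
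\end{itemize}
Finally, varying $d$ and $y$ for the pair $(j,1)$ moves the two moments approximately in the directions $(B,yB)$ and $(0,B)$, where $B=Q_1+(N-1)Q_j$. These matrices span $Q_1^\perp$. Scaling the weights and translating give the remaining two directions.

\textbf{Step 2:} Positive weights.

By \eqref{eq:quad} and Lemma \ref{lem:far}, the first correction to the energy of distant particles is a positive multiple of $R^{-2}e_1$, where
$$e_1=\sum_{a\neq b}t_a^{1+2/N}t_b\,\partial_{j_a}^4\partial_{j_b}^2\Gamma(x_a-x_b).$$
Call an equilibrium \emph{good} if its weights are positive, $\ker K$ is a line and $e_1\neq0$. The word $1,2,1$ at $-1,0,1$ has weights $1,\tau,1$, with $\tau=(N-1)2^{-N-3}$. Here $e_1$ is a positive multiple of $\frac{3}{N+1}\tau^{2/N}-\frac12<0$, so this equilibrium is good.

Take a good equilibrium with total quadrupole $A$, put $m_j:=(A,Q_j)$, and assume $m_jm_l<0$. The system with $A$ at $0$, $tQ_j$ at $1$ and $t'Q_l$ at $1+d$ is in equilibrium for
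$$t=-\frac{m_l}{(Q_j,Q_l)}\Big(\frac d{1+d}\Big)^{N+3},\qquad t'=\frac{m_j}{(Q_j,Q_l)}d^{N+3}.$$
These weights are positive for one of the two orders of the pair. Replace $A$ by a very small copy of the given equilibrium. We obtain a good equilibrium, because the small copy dominates $e_1$ and the reduced $3\times3$ matrix has rank two. In this way we first complete the initial word, and then append further pairs.

Let $\mathcal C$ be the closure of the cone of total quadrupoles of good equilibria. By Step 1, each $A\in\mathcal C\smallsetminus\{0\}$ is a limit of such quadrupoles with all $m_j\neq0$. It follows that $\operatorname{dist}(A+wB,\mathcal C)=o(w)$ as $w\to0^+$ whenever $B=|m_l|Q_j+|m_j|Q_l$ with $m_jm_l<0$, or $B=Q_j$ with $m_j=0$. Since the $Q_j$ positively span $\DD$, these $B$ positively span $A^\perp$. Given a unit vector $D$, a unit vector $A\in\mathcal C$ that maximizes $(A,D)$ is therefore $\pm D$. As $\mathcal C$ is more than a ray, $A=D$. So $\mathcal C=\DD$.

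A good equilibrium can be perturbed so that Step 1 applies. Since $K$ has rank $M-1$, the weights control the force in the dilation direction. Lemmas \ref{lem:far} and \ref{lem:scale} now give the result.
\end{proof}

\begin{proposition}\label{prop:axial}
For each $m\geq1$, the realized multipoles of pure order $m+2$ contain an open dense cone. The bodies consist of particles if $m=1$, and of blocks in $\cA_1$ with realized top order parts if $m\geq2$.
\end{proposition}

\begin{proof}
We pass from $m\geq0$ to $m+1$. Let $n:=N+3+2m$. Take $A,D\in\DD$ with $(A,A)=1$, $(A,D)=0$ and $(D,D)=d$. Put four blocks $\partial_1^m\partial_{P_a}\Gamma$ at $(x_a)=(-1,-\sigma,\sigma,1)$, where
$$P_1=A-D,\qquad P_2=D+\beta A,\qquad P_3=D-\beta A,\qquad P_4=-A-D.$$
Then $\sum P_a=0$ and $\sum x_aP_a=-2(1+\sigma\beta)A$. The energy is a nonzero multiple of $\sum_{a<b}(P_a,P_b)|x_a-x_b|^{1-n}$, and the equilibrium equations are
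\begin{equation}\label{eq:four}
\frac{\beta-d}{(1-\sigma)^n}=\frac{\beta+d}{(1+\sigma)^n}+\frac{1-d}{2^n},\qquad\frac{d-\beta^2}{(2\sigma)^n}=\frac{2(\beta+d)}{(1+\sigma)^n}+\frac{1-d}{2^n}.
\end{equation}
The first makes $\beta$ an affine function of $d$, so the second is quadratic in $d$. For $\sigma=\frac13$ and $0\leq d\leq\frac12$ we get $0<\beta<0.52$, because $n\geq6$. The second equation reads $d-\beta^2-2^{1-n}(\beta+d)-3^{-n}(1-d)=0$, and its left side changes sign between $0$ and $\frac12$. So there is a simple root $d(\sigma)\in(0,\frac12)$ for $\sigma$ near $\frac13$.

\textbf{Step 1:} Nondegeneracy modulo similarities.

Fix the two ends. The axial Hessian has eigenvalues proportional to
$$k_1=\frac{\beta-d}{(1-\sigma)^{n+1}}-\frac{\beta+d}{(1+\sigma)^{n+1}}\qquad\text{and}\qquad k_1+\frac{2(d-\beta^2)}{(2\sigma)^{n+1}}.$$
Both are positive by \eqref{eq:four}.

We treat bending and twisting by analytic continuation. Write
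$$A=T\nn+T^{-1}\bar\nn,\qquad D=\vartheta(T\nn-T^{-1}\bar\nn),$$
where $\nn\in\DD\otimes\mathbb C$, $(\nn,\nn)=0$, $(\nn,\bar\nn)=\frac12$, $|T|=1$ and $\vartheta^2=-d$. For a generic plane spanned by $A$ and $D$, we have $\nn_1/\nn_i\notin\R$ and $\nn_j\neq\nn_l$. Suppose that one of the determinants vanishes for all $\sigma$ near $\frac13$ and $|T|=1$. It is a Laurent polynomial in $T$. Letting $T\to\infty$, we see that it vanishes for the complex coefficients $P_a=z_a\nn$, where
$$(z_a)=(1-\vartheta,\ \vartheta+\beta,\ \vartheta-\beta,\ -1-\vartheta).$$
Letting $T\to0$ and reversing the axis, we get the same with $\bar\nn$ in place of $\nn$.

Continue these identities to $\sigma=1-\eta$. Expanding \eqref{eq:four} gives
$$\beta=d+O(\eta^n),\qquad d=-1+c\eta+O(\eta^2),\qquad c^2-nc+\tfrac12n(n+1)=0.$$
In particular, $c\notin\R$. After reversing the axis if necessary, $\vartheta\to-1$. Then $z_1\to2$, $z_1+z_2\sim c\eta$ and $z_3\sim z_4\sim-c\eta/2$. So we have two tight pairs, whose mutual interaction is of order $\eta^2$. If their internal Hessians are nondegenerate, their inverses are $O(\eta^{N})$, and eliminating them changes this interaction by $O(\eta^{N+2})$. Thus it suffices to check three two-block Hessians: one inside each pair, and one between the pairs.

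Let $u(x)=u_0+u_1x$ be the relative transversal displacement of two rigid axes. By \eqref{eq:bend}, two quadrupoles $\nn$ at $x<y$ contribute
$$-\lambda\frac{u(x)u(y)}{(y-x)^{N+4}}-\lambda'\frac{u_1^2}{(y-x)^{N+2}},\qquad\lambda=2\nn'\big(2(N+2)\nn'+\kappa\nn_1\big),\quad\lambda'=\nn'(2\nn'+\kappa\nn_1).$$
Here $\lambda\neq0$ and $\lambda'/\lambda\notin\R$. We must apply $\partial_x^m\partial_y^m$ to this expression inside a pair, and $(c-2\partial_x)\partial_x^m\partial_y^m$ between the pairs. Each determinant has the form $\lambda^2(M_0+M_1M_2\lambda'/\lambda)$. The numbers $M_j$ do not depend on $\nn$, and $M_1,M_2$ are the results of applying the operator to $(y-x)^{-N-4}$ and $(y-x)^{-N-2}$. They are nonzero, because $c\notin\R$. Inside a pair all $M_j$ are real, so the determinant is nonzero. Between the pairs it cannot vanish for both $\nn$ and $\bar\nn$. For twisting, \eqref{eq:twist} gives a nonzero multiple of $M_2$. In both cases we have a contradiction. So the equilibrium is nondegenerate for generic $(\sigma,A,D)$.

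\textbf{Step 2:} Moments and scale.

Put
$$V_a:=\sum_{b\neq a}\frac{P_b}{|x_a-x_b|^{n-1}},\qquad U_a^p:=\sum_{b\neq a}\frac{\sgn(x_a-x_b)P_b}{|x_a-x_b|^{p}}\quad(p>0).$$
For $\sigma$ near $\frac13$, the $A$-components of $V_2$ and $V_3$ are nonzero and opposite. So are the $D$-components of $U_2^p$ and $U_3^p$. The gradient of the energy in $(P_a)$ is proportional to $(V_a)$. Since $V_2\neq V_3$, the map $\sum P_a$ is a submersion on the manifold of equilibria. On its zero set, the next moment $\sum x_aP_a$ is a submersion too, because we may apply a common similarity of $\DD$ to all $P_a$. By the same freedom, we may assume that each $P_a$ lies in the dense cone already obtained, while $A$ ranges over a dense set of directions.

If $m=0$, we use the bodies of Proposition \ref{prop:Q} in Lemma \ref{lem:far}. Their third order moments $O_a$ give a correction proportional to $R^{-1}\sum(O_a,U_a^n)$. We make it nonzero by varying $O_2$. If $m\geq1$, we add to the blocks lower order terms $\eta\,\partial_1^{m-1}\partial_{O_a}\Gamma$ with $\sum O_a=0$. The correction is proportional to $\eta\sum(O_a,U_a^{n-2})$, which can be made nonzero since $U_2^{n-2}\neq U_3^{n-2}$.

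In both cases, Lemma \ref{lem:scale} gives bodies whose moments vanish up to order $m+2$ and whose moment of order $m+3$ is close to the chosen one. The moments of lower order are controlled in a triangular way by the lower order terms of the blocks. So the moment map is a submersion onto $\cA_{m+1}$. For $m\geq2$ we conclude with the substitution principle.
\end{proof}

To leave the axis we need an interpolation lemma. Below, axial multipoles are taken along lines parallel to any coordinate axis, and quadrupoles on these lines are diagonal.

\begin{lemma}\label{lem:runge}
Let $\cL=c+\R e_i$. Let $y_a\neq c$ be finitely many points such that the polynomials $t\mapsto|c+te_i-y_a|^2$ are pairwise coprime. For each $a$, let $P_a$ be a finite sum of quadrupoles located in the component of $\cL\smallsetminus\{y_a\}$ that contains $c$. Given $L$ and $J$, there is a multipole at $c$, axial along $\cL$ and with terms of order greater than $L$ only, that has the same $J$-jet as $P_a$ at $y_a$ for every $a$.
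\end{lemma}

\begin{proof}
We argue by duality. Let $\phi_a$ be multipoles at $y_a$ whose sum is annihilated by all these axial multipoles. Then, for each $D\in\DD$, the function $\sum_a\partial_D\phi_a(c+te_i)$ is a polynomial near $t=0$. Each term is a rational function times a power of $|c+te_i-y_a|$. Its continuation decays at infinity and is singular only at the roots of its own polynomial. As these roots are distinct for distinct $a$, each term vanishes. Hence $\la P_a,\phi_a\ra=0$ for every $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:body}]
It suffices to find a body of axial blocks satisfying $(a)$, $(b)$ and $(c)$. Indeed, we can then perturb their top order parts into the cone of Proposition \ref{prop:axial} and apply the substitution principle twice. Each time, we restore $(a)$ by means of $(b)$.

\textbf{Step 1:} A rigid joint.

Let $B\in\DD$ have distinct entries and $B_1=0$. On one side of $B$, put $Q_1+\eps B$ at distance $1$ and $-2^{N+3}\eps B$ at distance $2$ on the $x_1$-axis. Call the sum of these two fields $P^*$. The axial force on $B$ vanishes. For small $\eps\neq0$, $B$ is at a nondegenerate critical point in the field $P^*$. Indeed, the bending part was computed in Step 1 of Proposition \ref{prop:Q}, and the axial and twisting coefficients are nonzero multiples of $\eps$. The same works along every coordinate axis.

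\textbf{Step 2:} The movable quadrupoles.

Choose quadrupoles $C_b$ with simple eigenvalues and arbitrary principal axes, located at points $w_b$ that have no coordinate in common. We take sufficiently many, in general position, so that:
\begin{itemize}
\item their moments of orders $2,\ldots,L$ span all possible values;
\item the moments of these orders of $\sum_bC_b$ vanish;
\item a harmonic polynomial $\chi$ of degree at most $L$ is affine if $D^2\chi(w_b)$ commutes with $C_b$ for all $b$.
\end{itemize}
The second property is obtained by absorbing into the $C_b$ the coefficients of a linear relation.

At each $w_b$ choose the $4$-jet of a harmonic function $f$ such that $D^2f=C_b$, $D^3f=0$, and $D^2\partial_{C_b}f$ has a very small inverse. This is possible because $\partial_{C_b}$ maps harmonic quartics onto harmonic quadratics. In such a field, $C_b$ is at a nondegenerate critical point. Let $\lambda_j$ be its eigenvalues. In its principal axes, its polarizability is a positive multiple of
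\begin{equation}\label{eq:pol}
\sum_{j<l}\big(\partial_j\partial_l\chi(w_b)\big)^2,
\end{equation}
plus an arbitrarily small term coming from translations. This is because a rotation by $\alpha$ in the plane $(j,l)$ contributes $-(\lambda_j-\lambda_l)^2\alpha^2\pm2(\lambda_j-\lambda_l)\alpha\,\partial_j\partial_l\chi$.

\textbf{Step 3:} A frame without low moments that produces these jets.

A multipole annihilated by all $\partial_D$, $D\in\DD$, is zero. So, by duality, the jet chosen at $w_b$ is that of a finite sum of diagonal quadrupoles at generic points. Pass through all these points a sequence of distinct lines $\cL_1,\ldots,\cL_n$, parallel to coordinate axes and avoiding the $w_b$, such that $\cL_i$ meets $\cL_{i+1}$ at a point $y_i$. Assign each of those quadrupoles to a line containing it. Choose generic centers $c_i\in\cL_i$. Let $(P_i^*,B^i)$ be a joint along $\cL_i$, with $B^i$ at $y_i$ and $P_i^*$ on the side of $c_i$.

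By Lemma \ref{lem:runge} we choose, successively, axial blocks $\Phi_i$ at $c_i$, with terms of order greater than $L$, that have to sufficiently high order
\begin{itemize}
\item the jet of $B^{i-1}$ at $c_{i-1}$, and the zero jet at $c_j$ for $j<i-1$;
\item the jet of $P_i^*$ at $y_i$;
\item at each $w_b$, the jet of the quadrupoles for $w_b$ that were assigned to $\cL_i$.
\end{itemize}
To second order in the displacements, $\Phi_i$ and $\Phi_{i+1}$ interact like $P_i^*$ and $B^i$, and the other pairs do not interact. So these blocks form a body. Its field has the required jets, and it has no moments of order at most $L$, however its blocks are displaced.

Now add the blocks $\eta t_bC_b$, with $\eta>0$ small and $t_b$ near $1$. The implicit function theorem gives a body in which all blocks are displaced by $O(\eta)$. By Step 2 it satisfies $(b)$, and we can choose the $t_b$ so that $(a)$ holds. On polynomials of degree at most $L$, its polarizability is $\eta$ times the sum of those in Step 2, plus $O(\eta^2)$. So \eqref{eq:pol} gives $(c)$.
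\end{proof}

\section{Equilibria in the domain}\label{sec:eq}

In this section we prove Theorem \ref{thm:eq}.

Take a body as in Theorem \ref{thm:body}, contained in $B_{1/2}(0)$. Let $f$ be harmonic and near $1$ in $B_1(0)$, and let $P$ be a small multipole with terms of orders $2,\ldots,L$. By $(b)$, we can choose the parameters smoothly so that
$$\Phi(f)=P^0+P+\tau(f,P),$$
where $P^0$ has order at most $1$ and the \emph{tail} $\tau$ has no moments of order at most $L$.

\begin{lemma}\label{lem:fill}
Let $m\in\R$. If $f$ exerts no force on $m\Gamma+P+\tau(f,P)$, then $P^0=m\Gamma$ and the body is at a critical point in the field $f$.
\end{lemma}

\begin{proof}
By \eqref{eq:ward}, $\la P^0-m\Gamma,\tilde Xf\ra=0$ for all $X$. The functions $\tilde Xf$ are close to the functions $X1$, which span the affine ones. So $P^0=m\Gamma$. Then the derivatives along rigid motions vanish as well.
\end{proof}

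The next lemma lets neighboring bodies exchange prescribed forces. We measure forces at a point $a$ with a fixed norm on $\fg^*$, translated to $a$.

\begin{lemma}\label{lem:bond}
Let $L_*:=4N+10$ and $\eps>0$. There is $L$ with the following property. To each edge $\{a,b\}$ of $\mathbb Z^N$, $b=a+e_i$, we can attach a multipole $P_{ab}$ at $a$ and a multipole $P_{ba}(w)$ at $b$, linear in $w\in\fg^*$, with terms of orders in $[L_*,L]$, such that
$$\la P_{ab},XP_{ba}(w)\ra=w(X).$$
If $|w|\leq1$ on all edges, the force between two of these multipoles that lie at different points $a,c$ and belong to different edges is at most $\eps|a-c|^{-2N-3}$. The choice is translation invariant.
\end{lemma}

\begin{proof}
For a generic multipole $P$ of order $L_*$, the map $X\mapsto XP$ is injective. No nonzero $XP$ is a polynomial, so derivatives of order at least $L_*$ at another point separate these functions. This gives a pair with the first property. Shrink it to a pair at distance $2\eta$, placed on the edge around its midpoint, and normalize it to keep that property. Both fields are then $O(\eta^{L_*-2})$ at unit distance. This gives the second property for small $\eta$.

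Finally, expand each field in multipoles at the nearer endpoint. The expansions contain only orders at least $L_*$, and they converge uniformly outside the disjoint balls of radius $\frac12(1-\eta)$. Truncate them at a large order $L$, and restore the first property by a linear change of $w$ close to the identity.
\end{proof}

\begin{proposition}\label{prop:eq}
If $\Omega$ is not conformally starshaped, there is an equilibrium in $\Omega$ that is not fixed by any nonzero element of $\fg$.
\end{proposition}

\begin{proof}
Let $\vr_\mu$ and $h_\mu$ be given by Lemma \ref{lem:source}. Fix a finite union $K\subset\Omega$ of closed cubes of a grid, whose interior is connected and contains the supports of all $\vr_\mu$. We may assume that the inner distance in the interior of $K$ is comparable to the Euclidean one. Subdivide $K$ into cubes $C_a$ of small side $\delta$ and center $x_a$, indexed by points of $\mathbb Z^N$.

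Let $|w|_a$ be the norm of a force in the variable $(x-x_a)/\delta$. That is, $|w|_a$ is the supremum of $\delta^{2-N}|w(X)|$ over $X=\delta\hat X((x-x_a)/\delta)$ with $|\hat X|\leq1$. Then
$$|w|_a\leq C\delta^{1-N}|w|,\qquad|w|_b\leq C(1+|a-b|)^2|w|_a.$$
A \emph{flow} is a family $w_{ab}=-w_{ba}\in\fg^*$ indexed by adjacent cubes. Its divergence is $\sum_bw_{ab}$, and its size is $\max|w_{ab}|_a$.

\textbf{Step 1:} Three ways to produce a flow.

First, the forces $X\mapsto\int_{C_a}\vr_0Xh_0$ are the divergence of a flow $w^0$ of size $O(\delta)$. Indeed, $\vr_0Xh_0$ has integral zero. So it equals $\dv J(X)$, with $J(X)$ smooth, supported in the interior of $K$, and linear in $X$. Write $J(X)$ at each point in terms of $X$, $DX$ and $\nabla\dv X$ there. For a matrix function $S$, the divergence-free field
$$\sum_{j,l}\partial_j\big(S_{il}\partial_lX_j-S_{jl}\partial_lX_i\big)$$
contains $\frac1N\nabla\dv X$ with the coefficient $(N-1)S-S^T+(\tr S)I$, which is an invertible function of $S$. So we may assume that $J(X)$ involves only $X$ and $DX$. This is the usual improvement of a stress tensor \cite{ccj}. The fluxes of $J$ through the faces form the flow $w^0$.

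Second, let $e_{ac}=-e_{ca}$ be given for all pairs, with $|e_{ac}|_a\leq\eta|a-c|^{-2N-3}$. Send each $e_{ac}$ along a path of cubes of length at most $C|a-c|$. This gives a flow of size at most $C_1\eta$, with divergence $\sum_ce_{ac}$, where $C_1$ depends only on $K$.

Third, if $\sum_ar_a=0$, then $(r_a)$ is the divergence of a flow with $|w_{ab}|\leq C\delta^{-1}\max|r_a|$. One obtains it by partial summation along the coordinate directions in the cubes of $K$, after balancing the totals between adjacent cubes. Its size is at most $C\delta^{-N}\max|r_a|$. The last two constructions are linear.

\textbf{Step 2:} The trial fields.

Apply Lemma \ref{lem:bond} with $\eps$ much smaller than $1/C_1$, and take the body of Theorem \ref{thm:body} for this $L$. We will put a copy of it in each ball $B_{\theta\delta}(x_a)$, with all fields multiplied by $h_0(x_a)$. Here $\theta^{N-2+L}=C_2\delta^{1/4}$ and $C_2$ is a large constant.

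The unknowns are $\mu\in\fk^\perp$ with $|\mu|\leq\delta^{3/4}$, a flow $w$ of size at most $\delta^{1/2}$, and tails $\tau_a$. The tails range over a compact convex set of fields that contains all $\tau(f,P)$, rescaled to the balls. Set
$$\Psi_a:=m_a\Gamma(\cdot-x_a)+P_a+\tau_a,\qquad m_a:=\int_{C_a}\vr_\mu.$$
In the variable $(x-x_a)/\delta$, the field $P_a$ is $\delta^{1/4}$ times the sum of the multipoles that Lemma \ref{lem:bond} attaches to $a$ for the forces $\delta^{-1/2}w_{ab}$. In the same variable, the tail is $O(\theta\delta^{1/4})$ at unit distance.

Define $f_a$ from the $\Psi_a$ as in \eqref{eq:fa}. By comparison of sums with integrals, the part of $f_a$ due to the monopoles has value and gradient at $x_a$ within $O(\delta|\log\delta|)$ of those of $h_\mu$. The rest of $f_a$ is $O(\delta^{1/4})$. So $f_a/h_0(x_a)\to1$ uniformly on $B_{\theta\delta}(x_a)$. On the scale of this ball, $P_a$ is $O(1/C_2)$. Hence the tail $\tau(f_a,P_a)$ is defined.

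\textbf{Step 3:} A fixed point.

The force $W_a$ of $f_a$ on $\Psi_a$ can be written as
$$W_a(X)=\sum_bw_{ab}(X)+\sum_ce_{ac}(X)+\int_{C_a}\vr_0Xh_0+r_a(X).$$
Here $e_{ac}=-e_{ca}$ collects all direct forces between $\Psi_a$ and $\Psi_c$, except for $w_{ac}$ and the force between the two monopoles. On the scale of the cubes, the monopoles are $O(\delta^2)$. So Lemma \ref{lem:bond} gives
$$|e_{ac}|_a\leq(C\eps+o(1))\,\delta^{1/2}|a-c|^{-2N-3}.$$
The terms involving $H$ together with some $P_c$ or $\tau_c$ are $O(\delta^{N+1})$, because all orders are at least $L_*$. Therefore,
$$|r_a|\leq C\delta^{N+3/4},\qquad W:=\sum_aW_a=\sum_ar_a=\mu+O(\delta|\log\delta|).$$
By \eqref{eq:total}, $W\in\fk^\perp$. Let $w^e$ and $w^r$ be the flows given by Step 1 for $(e_{ac})$ and for $(r_a)$ minus its mean. For small $\delta$, the flow $w^0+w^e+w^r$ has size at most $\delta^{1/2}$. So the continuous map
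$$(\mu,w,(\tau_a))\mapsto\big(\mu-W,\ -w^0-w^e-w^r,\ (\tau(f_a,P_a))\big)$$
takes our compact convex set into itself. At a Schauder fixed point, $W=0$ and every $W_a$ vanishes. By Lemma \ref{lem:fill}, the $\Psi_a$ are the fields of an equilibrium.

This equilibrium has poles in every cube. A nonzero conformal vector field cannot vanish at all of them if $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eq}]
Let $y_0$ be the equilibrium just found, with field $h$. We restrict its states to a slice transversal to the motions generated by $\fk$. Let $Z$ be the finite dimensional kernel of the Hessian on this slice. Write $h[\dot y]$ for the variation of $h$ along a tangent vector $\dot y$.

If $\psi\in Z$, $X\in\fg$ and $h[\psi]+Xh=0$, then $\psi=0$ and $X=0$. Indeed, $(X\cdot\nu)\partial_\nu h=0$ on $\partial\Omega$, so $X\in\fk$ by unique continuation. Comparing poles, we see that $\psi$ is a motion generated by $\fk$. So $\psi=0$, and then $X$ fixes $y_0$.

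Fix a point $x_0$, outside the balls $B_a$, with $h(x_0)>0$. The nonzero elements of the finite dimensional space $V:=\{h[\psi]+Xh:\psi\in Z,\ X\in\fg\}$ vanish at $x_0$ to order at most some $L_0$. Choose $M$ large in terms of $N$ and $L_0$, and then $L\geq3M$. Put the body of Theorem \ref{thm:body} in $B_r(x_0)$, with its parameters chosen so that its moments of orders $2,\ldots,L$ vanish in the field $h$. We measure moments and polarizability in the variable $(x-x_0)/r$. By \eqref{eq:ward}, the moments of orders $0$ and $1$ are $O(r^L)$. So the gradient of $\cE_\Omega$ at the enlarged configuration is $O(r^L)$.

We claim that the Hessian has an inverse of norm at most $r^{-M}$ for small $r$. Otherwise, along a sequence $r\to0$, there are unit vectors on which it is $O(r^M)$. Such a vector consists of a variation $\dot y$, a rigid motion $\xi$ of the new body, and a variation of its slice variables. Let $\dot\Phi$ be the change of field caused by the last one, and let $|\dot\Phi|$ be the size of its moments of order at most $M$. We write $\approx$ for equality up to $O(r^{M-C})$, with $C$ depending only on $N$. The linearized equations give $\psi\in Z$ such that
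\begin{gather*}
\dot y\approx\psi+O(r|\dot\Phi|),\qquad\dot\Phi\approx\Pi\big(h[\psi]+\xi h\big)+O(r|\dot\Phi|),\\
\la\dot\Phi,h[\psi]\ra\approx0,\qquad\la\dot\Phi,\xi h\ra\approx0.
\end{gather*}
Differentiating \eqref{eq:ward} gives $\la\dot\Phi,\tilde Xh\ra\approx0$ and $|\Pi(\tilde Xh)|\approx0$ for bounded $X$. Choose $X$, a combination of a dilation and a special conformal field centered at $x_0$, so that
$$\chi:=h[\psi]+\xi h+\tilde Xh\in V$$
vanishes at $x_0$ together with its gradient. In the original variables, $X$ is bounded and $|\tilde X|\leq C|X|$. Let $\|\chi\|_r:=\sup_{B_r(x_0)}|\chi|$. We obtain
$$|\dot\Phi|\leq C\|\chi\|_r+O(r^{M-C}),\qquad\Pi(\chi,\chi)\leq Cr\|\chi\|_r^2+O(r^{M-C}).$$
On the other hand, the Taylor polynomial of $\chi$ of degree $L_0$ dominates in $B_r(x_0)$, and $\|\chi\|_r\geq cr^{L_0}\|\chi\|_V$. So Theorem \ref{thm:body}$(c)$ gives $\Pi(\chi,\chi)\geq c\|\chi\|_r^2$. As $M$ is large, $\chi\to0$ in $V$. Hence $\psi\to0$ and $\xi+\tilde X\to0$. The latter implies $X\to0$, and then $\xi\to0$. So the whole vector tends to zero. This contradiction proves the claim.

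The third derivatives are bounded and $L\geq3M$. So Newton's method gives a nondegenerate critical point on the slice. By invariance, it is a nondegenerate equilibrium.
\end{proof}

\section{From equilibria to solutions}\label{sec:pde}

It remains to prove Theorem \ref{thm:pde}. Let $U_\lambda(x):=\lambda^s(\lambda^2+|x|^2)^{-s}$. Recall that, on the sphere, the linearization at a bubble is $-\Delta-N$. Its kernel consists of the first spherical harmonics, and on their complement it has a Green function bounded by $C|x-y|^{2-N}$.

\begin{lemma}\label{lem:bubble}
Let $D:=B_{1/4}(0)$, and let $h$ range over a bounded set of harmonic functions in $D$. For small $\lambda$, there are an affine function $p$ and a solution $V=U_\lambda+\psi$ of
$$-\Delta V=1_D\,\gamma\big(V+\lambda^s(h-p)\big)\quad\text{in }\rn$$
such that
$$|\psi(x)|\leq C\lambda^{s+2}|\log\lambda|(1+|x|)^{2-N},\qquad\|p-h(0)-\nabla h(0)\cdot x\|_{C^1(D)}\leq C\lambda^2|\log\lambda|.$$
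They depend continuously on $\lambda$. The map $h\mapsto\psi$ is Lipschitz, with the same bound.
\end{lemma}

\begin{proof}
Write $h-p=h_2-p'$, where $h_2=O(|x|^2)$ and $p'$ is affine. The equation is
$$-\Delta\psi-\gamma'(U_\lambda)\psi+1_D\gamma'(U_\lambda)\lambda^sp'=1_D\gamma'(U_\lambda)\lambda^sh_2+\mathcal N.$$
The first term on the right is $O(\lambda^{s+2}(\lambda+|x|)^{-2})$. For $|\phi|\leq CU$ we have $|\gamma(U+\phi)-\gamma(U)-\gamma'(U)\phi|\leq CU^{2^*-3}\phi^2$. So, under the stated bounds, $|\mathcal N|\leq C\lambda^{s+2}(1+|x|)^{-N-2}$, and its Lipschitz constant in $(\psi,p')$ tends to zero. The term with $h_2$ is orthogonal to $\lambda\partial_\lambda U_\lambda$ and $\partial_iU_\lambda$, by harmonicity. The pairings of these functions with $\mathcal N$ are $O(\lambda^{2s+2})$, while their pairings with the term in $p'$ form an invertible diagonal matrix of order $\lambda^{2s}$. This determines $p'$. The bound on the Green function and the contraction principle finish the proof.
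\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pde}]
In the first four steps we treat one particle, normalized to $B:=B_4(0)$. Let $v\in\cX_k$ with $\|v\|\leq\eps_0$, and let $f\in C^1(\overline B)$ be harmonic with $\|f-1\|_{C^1}\leq\eps_0^2$. All estimates are uniform in $(v,f)$.

\textbf{Step 1:} A crown with one bubble removed.

Identify $S_k$ with $\rn\cup\{\infty\}$ by the stereographic chart that is isometric at $z_0$, followed by $z\mapsto(1+\alpha_0)^{1/s}z/|z|^2$. Functions are transported with weight $s$. Then $B$ becomes the complement of a cap $D_0$ around $z_0$, and the constant $1$ becomes $(1+\alpha_0)|z-z_0|^{2-N}$. For $j\neq0$, let $D_j$ be the ball of radius $\frac14$ in the stereographic chart at $z_j$. Let $D_*:=S_k\smallsetminus\bigcup_jD_j$.

The constant $b:=(2\rho_k)^{-s}$ solves the equation on $S_k$. Let $q=(1+o(1))b/\Lambda_k$, to be fixed below, and let $\lambda_j^s:=q(1+\alpha_j)$. Note that $\lambda_j=O(1/k)$. In $B$ we look for
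$$u=q(\Phi+f),\qquad q\Phi=\sum_{j\neq0}V_j-b(1+\psi).$$
Here $V_j$ and $p_j$ are given by Lemma \ref{lem:bubble} in the chart at $z_j$, for $h_j:=\lambda_j^{-s}(u-V_j)$. On the sphere rescaled to radius one, $\psi$ is orthogonal to the first harmonics and solves
\begin{equation}\label{eq:central}
\big(-4\Delta+N(N-2)\big)(1+\psi)=1_{D_*}\big(\gamma(1+\psi-w)+Y\big),\qquad w:=b^{-1}\Big(\sum_{j\neq0}V_j+qf\Big),
\end{equation}
for some first harmonic $Y$. On $D_*$, the function $w$ is bounded. If $d$ is the distance to the points $z_j$ on the unit sphere, then $w=O((1+kd)^{3-N})$ for $N\geq4$, and $w=O(\log(4/d)/\log k)$ for $N=3$. So \eqref{eq:central} is solved by contraction, and
$$\|\psi\|_{C^1}\leq Ck^{-1}\log k\quad(N\geq4),\qquad\|\psi\|_{C^1}\leq C/\log k\quad(N=3).$$
The functions $h_j$ defined by the resulting $u$ are harmonic in $D_j$. They are bounded by a fixed constant, by the estimate on chords in Lemma \ref{lem:ring}. The map $(h_j)\mapsto(V_j)\mapsto\psi\mapsto(h_j)$ has Lipschitz constant $O(k^{-2}\log^2k)$. So it has a fixed point, which depends continuously on $(v,f)$. The function $u$ solves $-\Delta u=\gamma(u)$ in $B$ if all $p_j$ and $Y$ vanish.

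For $N\geq4$ put $\Psi_v:=0$. For $N=3$ let $\Psi_v$ solve \eqref{eq:central} with $D_*$ replaced by the whole sphere and $w$ replaced by
$$w_v:=\frac qb\sum_j(1+\alpha_j)\min\{1,|z-z_j|^{-1}\},$$
with distances measured on $S_k$. The two right-hand sides differ by a bounded function on the caps $D_j$, and elsewhere by the effect of $w-w_v=O(k^{-1}+|z-z_0|^{-1})$. So, in all dimensions, $\|\psi-\Psi_v\|_{C^1}\leq Ck^{-1}\log k$ on the unit sphere. By symmetry, $\Psi_0$ has a critical point at every $z_j^0$, with a common value $\bar\Psi=o(1)$. By the intermediate value theorem, we fix $q=q_k$ such that
$$q_k\Lambda_k=b(1+\bar\Psi).$$
Then $q_k\to0$ and $q_{k+1}/q_k\to1$.

\textbf{Step 2:} The equations to be solved.

Let $\mathfrak s\subset\fg$ be spanned by the dilation $X_0(x)=x$, the translations, and the rotations that tilt the $x_1$-axis. We impose
\begin{itemize}
\item[$(E_1)$] $p_j=0$ for all $j\neq0$, except for the $N-1$ components of $\nabla p_{j_k}$ normal to the circle;
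\item[$(E_2)$] $\int_B(-\Delta u-\gamma(u))Xu=0$ for all $X\in\mathfrak s$.
\end{itemize}
These imply that $u$ is a solution in $B$. To see this, let $F$ be the omitted part of $\nabla p_{j_k}$. Under $(E_1)$, the error $-\Delta u-\gamma(u)$ is a multiple of $Y$ on $D_*$, equals $\gamma(u-\lambda_{j_k}^sp_{j_k})-\gamma(u)$ on $D_{j_k}$, and vanishes elsewhere. On the unit sphere, $\psi-w\to0$ in $W^{1,1}(D_*)$. So, after multiplying $Y$ and $F$ by nonzero constants, $(E_2)$ reads
$$\int_{S^N}Y\dv X+F\cdot X(z_{j_k})=o(|Y|+|F|)\,|X|.$$
The tilts are rotations of the sphere that move $z_{j_k}$ in all normal directions. The divergences of the dilation and the translations span the first harmonics. Hence $Y=0$ and $F=0$.

By \eqref{eq:poh}, the integral in $(E_2)$ is $c_Nq^2(\la\Phi,Xf\ra+o(1))$. Moreover, $\la\Phi,X_01\ra$ is $s(1+\alpha_0)$ times the value of $\Phi$ at $z_0\in S_k$. So the equation for $X_0$ takes the place of the charge equation of the missing bubble. By Lemma \ref{lem:bubble} and Step 1, this equation and $(E_1)$ can be written together as
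\begin{equation}\label{eq:red}
E_k'(v)+T_k(v,f)-(1+\bar\Psi)^{-1}\Theta_v=o(1)\quad\text{in }\cX_k^*.
\end{equation}
Let us explain the terms. The errors are $O(k^{-1}\log^2k)$ in each charge equation and $O(k^{-2}\log^2k)$ in each position equation. They are $o(1)$ in $\cX_k^*$ because $|\xi_j|\leq k^{1/2}\|v\|$. The term $T_k$ is the contribution of $f-1$. For $0<|j|\leq k/2$, its $j$-th components are $O(|j|^{2-N})$ and $O(|j|^{1-N})$ times $\|f-1\|_{C^1}$. So its norm and its Lipschitz constant in $v$ are $O(\eps_0^2)$. Finally, $\Theta_v$ has the components
$$\theta_j:=\Lambda_k\big(\Psi_v(z_j)-\bar\Psi\big),\qquad G_j:=(1+\alpha_j)\Lambda_k\nabla_{S_k}\Psi_v(z_j).$$

\textbf{Step 3:} $A_k^{-1}\Theta_v\to0$.

We may assume that $N=3$. We first show that
\begin{equation}\label{eq:theta}
|\theta_j|+k|G_j|\leq Ck^{-1/2}.
\end{equation}
Given $j$, rotate the configuration by an angle $O(k^{-1/2})$ so that $z_j=z_j^0$. On the unit sphere, the point $z_{j\pm n}$ is then displaced by $O(n^{1/2}/k)$. Hence
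$$\Lambda_k\int\frac{|w_v-w_0|(z)}{|z-z_j|^2}\,dz\leq\frac Ck\sum_{|n|\leq k/2}\Big(|\alpha_{j+n}|\log\frac{2k}{1+|n|}+\frac1{(1+|n|)^{1/2}}\Big)\leq Ck^{-1/2}.$$
The same bound holds with the kernel $|z-x|^{-1}$, for every $x$. Subtracting the equations for $\Psi_v$ and $\Psi_0$, we first get $\Lambda_k\|\Psi_v-\Psi_0\|_\infty\leq Ck^{-1/2}$, and then \eqref{eq:theta}.

On the unit sphere, $\Lambda_k\Psi_v$ is bounded in every $W^{2,p}$. So the component of $G_j$ along the circle is $\theta_{j+1}-\theta_j$, up to an error of $\ell^1$-norm $o(k^{-1/2})$. This error is negligible in $\cX_k^*$. Extend the rest of $\Theta_v$ to a functional that vanishes on rotations. This adds normal forces $O(k^{-1/2})$ at $0$ and $j_k$. By \eqref{eq:theta}, the normalized Fourier coefficients are $O(1/(1+|m|))$. So, by Lemma \ref{lem:ring} and dominated convergence, it suffices to treat a fixed mode $m$.

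The normalized normal symbols, for $m\neq\pm1$, grow like $\log k$. The charge and tangential components of $\Theta_v$ are, up to $o(1)$, a bounded multiple of $(1,im)$. The first column of their normalized symbol has length of order $\log k$, and its direction tends to $(1,im)$, since $b_m\sim ma_m$. As the inverse symbol is bounded, the claim follows.

\textbf{Step 4:} The limit $k\to\infty$.

By Step 3, equation \eqref{eq:red} is
\begin{equation}\label{eq:fix}
v+A_k^{-1}\big(E_k'(v)-A_kv+T_k(v,f)\big)=o(1).
\end{equation}
By Lemma \ref{lem:ring}, the second term has norm $O(\eps_0^2)$ and Lipschitz constant $O(\eps_0)$. So, without the error, the equation has a unique solution $v_k(f)$, and every solution of \eqref{eq:fix} is within $o(1)$ of it. In the same way, \eqref{eq:chart} has a unique small critical point $v(f)$ in the variable $v$.

Each component of the equation is a series whose tails are uniformly small, by the Cauchy-Schwarz inequality and the estimate on chords. So every coordinatewise limit of $v_k(f)$ solves the limit equation, and equals $v(f)$. The same estimate and \eqref{eq:theta} show that $\Phi\to\Phi_{v(f)}$ in $\{|x|\geq2\}$. The convergence is uniform in $f$, because these equations involve $f$ only on a compact subset of $B$.

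\textbf{Step 5:} The degree argument.

Let $\Phi^0$ be the total field of the given equilibrium. As $X\Phi^0\neq0$ for $X\neq0$, there is a space $\mathcal Y$ of harmonic polynomials such that $\la\Phi^0,X\phi\ra$ is a perfect pairing on $\fk\times\mathcal Y$. Then the equilibrium, together with $\phi=0$, is a critical point of
\begin{equation}\label{eq:lagr}
\cE_\Omega+\la\Phi-\Phi^0,\phi\ra,\qquad\phi\in\mathcal Y,
\end{equation}
with invertible Hessian.

Let $t\to0^+$. For each particle, with amplitude $\omega_a$, choose $k_a$ such that $q_{k_a}/t\to\omega_a$. Perform Step 1 in the ball $B_a$, moved by a small translation and tilt $g_a$. This gives a function $t\Phi_a$, whose Laplacian is supported in that ball. Put $\Phi:=\sum\Phi_a$ and
$$u:=t\,(\Phi-H\Phi+\phi+\varphi),$$
where $\varphi$ vanishes on $\partial\Omega$, and $-\Delta\varphi$ equals $t^{-1}\gamma(u)$ outside the balls and zero inside them. By contraction, $\varphi=O(t^{2^*-2})$ in every $W^{2,p}(\Omega)$.

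The unknowns are $(v_a,f_a,g_a)$ and $\phi$. The equations are $(E_1)$ and $(E_2)$ for each particle, together with
$$f_a=t^{-1}u-\Phi_a\ \text{ in the $a$-th ball},\qquad\la\Phi-\Phi^0,\cdot\ra=0\ \text{ on }\mathcal Y.$$
This system is a compact perturbation of the identity in the $f_a$, and it is finite dimensional in the other unknowns. By Step 4, we can remove the errors by a homotopy and eliminate $v_a=v_{k_a}(f_a)$, without changing the Leray-Schauder degree. What remains converges uniformly to the critical point equations of \eqref{eq:lagr}, with the $v_a$ eliminated. These have a nondegenerate zero. So the degree in a small fixed neighborhood is $\pm1$, and the system has a solution for every small $t$.

By Step 2, $-\Delta u=\gamma(u)$ in $\Omega$ and $u=t\phi$ on $\partial\Omega$. Let $X\in\fk$. By \eqref{eq:poh}, both $\int_\Omega\gamma(u)Xu$ and $\int_\Omega\gamma(u)X(u-t\phi)$ vanish. Therefore,
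$$0=(c_Nt)^{-1}\int_\Omega\gamma(u)X\phi=\la\Phi,X\phi\ra+o(|X||\phi|).$$
As $\Phi$ is close to $\Phi^0$, this forces $\phi=0$. So a constant multiple of $u$ solves \eqref{eq:problem}. It is positive at the centers of the bubbles $V_j$, and negative on most of each region $D_*$. The number of bubbles tends to infinity as $t\to0$, and so does the energy.
\end{proof}

\end{document}
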